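# Extremal Lagrangian tori in $\mathbb{CP}^n$ are monotone, and any two of them intersect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Fano toric complete intersection with $[\omega]=c_1(X)$. We prove that every Lagrangian torus in $X$ with integer disk areas is monotone, and that any two such tori intersect. For $\mathbb{CP}^n$ this proves a conjecture of Cieliebak and Mohnke. For $S^2\times S^2$ it answers a question of Hind and Kerman. The proof lifts the tori to a contact sphere with periodic Reeb flow and applies finite-dimensional equivariant critical point theory.

## 1. Introduction

All Lagrangians are closed, connected and embedded. A Lagrangian $L\subset (X,\omega)$ is *integral* if $\omega(\pi_2(X,L))\subset\mathbb Z$. If $X$ is Fano with $[\omega]=c_1(X)$, a Lagrangian torus is *monotone* exactly when its Maslov class satisfies $\mu=2\omega$ on $\pi_2(X,L)$. Since $\mu$ is even, monotone tori are integral.

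We settle two problems.

* Cieliebak and Mohnke call a Lagrangian torus *extremal* if it maximizes the least positive disk area. By their main theorem, the extremal tori in $\mathbb{CP}^n$, with lines of area $n+1$, are the integral ones. They conjectured that every extremal torus in $\mathbb{CP}^n$ is monotone [CM, Conjecture 1.8].
* Hind and Kerman asked whether every pair of monotone Lagrangian tori in $S^2\times S^2$ intersects [HK, Question 1.4].

### Previous results

Integral tori are known to be monotone in $S^2\times S^2$ (Hind–Kerman [HK]) and in $\mathbb{CP}^2$ (Faisal [Fa]). Both proofs use four-dimensional methods. Faisal and Li [FL] list the conjecture as open in higher dimensions.

The general intersection theorems known so far take one of the two tori to be standard.

* Every integral torus meets the Clifford torus in $S^2\times S^2$ [HK], in the blow-ups of $\mathbb{CP}^2$ at one to five points (Boustany [Bo]), and in $\mathbb{CP}^n$ (Faisal–Li [FL]).
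* In a monotone toric manifold, every integral aspherical spin Lagrangian meets the monotone toric fibre [Pa].

### Main result

Let $T\subset (S^1)^N$ be a subtorus with Lie algebra $\mathfrak t\subset\mathbb R^N$. It acts on $\mathbb C^N$ with moment map $\langle J(z),\xi\rangle=\pi\sum\xi_j|z_j|^2$. Assume that $\mathfrak t$ contains a vector $(w_1,\dots,w_N)$ of positive integers.

Let $f=(f_1,\dots,f_m)$, $m\ge0$, be polynomials that are $T$-semi-invariant with weights $\chi_1,\dots,\chi_m\in\mathfrak t^*$. Put
$$Z=\Big\{z: f(z)=0,\ \ \langle J(z),\xi\rangle=\sum_j\xi_j-\sum_i\chi_i(\xi)\ \text{ for all }\xi\in\mathfrak t\Big\}.$$
Suppose that $Z$ is nonempty and connected, $T$ acts freely on $Z$, and $df$ is surjective along $Z$. We call the Kähler quotient $X=Z/T$ a *Fano toric complete intersection*. By adjunction $[\omega]=c_1(X)$, so $X$ is Fano and hence simply connected.

This class contains all closed monotone toric manifolds ($m=0$) and all smooth Fano complete intersections in projective space. It also contains the del Pezzo surfaces of every degree. Those of degree $5$, $2$ and $1$ are hypersurfaces in $\mathbb P^1\times\mathbb P^2$, $\mathbb P(1,1,1,2)$ and $\mathbb P(1,1,2,3)$.

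**Theorem 1.1.** *Let $X$ be a Fano toric complete intersection.*

1. *Every integral Lagrangian torus in $X$ is monotone.*
2. *Any two integral Lagrangian tori in $X$ intersect.*

**Corollary 1.2.**

1. *For every $n$, a Lagrangian torus in $\mathbb{CP}^n$ is extremal if and only if it is monotone.*
2. *Any two monotone Lagrangian tori in $X$ intersect. This applies to $S^2\times S^2$ and $\mathbb{CP}^n$. In particular, no monotone torus in $X$ can be displaced by a symplectomorphism.*
3. *In the open ball $\{\pi|z|^2<n+1\}\subset\mathbb C^n$, every integral torus satisfies $\mu=2\omega$, and any two intersect. The same holds in the open cube $\{\max_j\pi|z_j|^2<2\}$.*

For the last item, embed the ball in $\mathbb{CP}^n$ and the cube in $(S^2)^n$.

### Method and credits

We start from the geometric idea of Blakey, Chanda, Sun and Woodward [BCSW, §2.1], who build on work of Dimitroglou Rizell and Golovko. A Lagrangian with discrete area group lifts to a Legendrian in a circle-fibered contact manifold, and it can be studied through that lift.

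For an integral $L\subset\mathbb{CP}^n$, the Legendrian lifts sweep out a Lagrangian $P\subset S^{2n+1}$ and are the fibres of a map $P\to\mathbb R/\mathbb Z$. This map gives a lower bound on a cohomological index (Theorem 5.1). Periodicity of the Reeb flow gives a conflicting upper bound for two disjoint lifts (Theorem 3.1). The lower bound survives deformation in the direction $\omega-\mu/2$, so a non-monotone integral torus would produce two disjoint lifts. We do not use the holomorphic-curve theory of [BCSW].

The index is that of Fadell and Rabinowitz [FR], and the minimax values are modelled on Ekeland–Hofer [EH]. Hamiltonians adapted to a Lagrangian, and the resulting Maslov bounds, go back to Viterbo [Vi]. We also use Struwe's monotonicity trick [St] and a rescaling in the spirit of [Is, BSV]. Section 3 is inspired by Givental's nonlinear Maslov index [Gi], and Section 6 by the circle bundle construction of Biran and Cieliebak [BC].

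Lifts to $\mathbb C^N$ are also used in [Fa, FL, Pa], and the case $\tau_1=0$ of Theorem 5.1 is a variational counterpart of the capacity inequality of [FL]. The main new ingredients are Theorem 3.1 and the deformed case of Theorem 5.1.

## 2. The index and the action functional

Cohomology has rational coefficients. Let $u$ generate $H^2(BS^1)$. For an $S^1$-space $Y$ put
$$\operatorname{ind}Y=\inf\{k\ge0: u^k=0\text{ in }H^*_{S^1}(Y)\}.$$
We use four properties.

* **(I1)** An equivariant map $Y\to Y'$ gives $\operatorname{ind}Y\le\operatorname{ind}Y'$.
* **(I2)** For invariant open sets, $\operatorname{ind}(U\cup U')\le\operatorname{ind}U+\operatorname{ind}U'$. The index of an increasing or disjoint union of invariant open sets is the supremum of their indices.
* **(I3)** For a smooth action without fixed points, $H^*_{S^1}(Y)=H^*(Y/S^1)$, so $\operatorname{ind}Y\le(\dim Y+1)/2$. If $V$ is a complex representation without zero weights, its unit sphere has $\operatorname{ind}S(V)=\dim_{\mathbb C}V$.
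* **(I4)** For such $V$, disjoint invariant open sets $U,U'\subset S(V)$ satisfy $\operatorname{ind}U+\operatorname{ind}U'\le\dim_{\mathbb C}V$.

The first three are standard. For (I4), let $D=\dim_{\mathbb C}V$ and $k=\operatorname{ind}U\ge1$. The oriented orbifold $S(V)/S^1$ has cohomology $\mathbb Q[u]/u^D$. By Poincaré duality, some compactly supported class on $U/S^1$ pairs nontrivially with $u^{k-1}$. Its extension by zero is a nonzero multiple of $u^{D-k}$, and it vanishes on $U'/S^1$. This proves (I4).

On $\mathbb C^N$ let $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$ and $\omega=d\lambda$. For a loop $x(t)=\sum_l x_le^{2\pi ilt}$ and a continuous function $H$ put
$$A(x)=\int x^*\lambda=\pi\sum_l l|x_l|^2,\qquad \Phi_H(x)=A(x)-\int_0^1H(x(t))\,dt.$$
For smooth $H$, the critical points of $\Phi_H$ are the 1-periodic orbits of $\dot x=i\nabla H(x)$.

Let $E_M$ be the space of loops with modes $|l|\le M$, with the $L^2$ norm. The circle acts on loops by time translation, and its fixed points are the constant loops. A function $F$ is *homogeneous* if it is continuous and $F(sz)=s^2F(z)$ for $s\ge0$.

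**Definition 2.1.** A compact set $C\subset\mathbb C^N$ is *large* if there is a constant $\kappa$ with the following property. For every homogeneous $F$ and every $b>0$ with $F|_C<b$,
$$\operatorname{ind}\{x\in E_M:\Phi_F(x)>0\}\ \ge\ NM-b-\kappa$$
for all sufficiently large $M$.

## 3. Large sets intersect

Fix positive integers $w_1,\dots,w_N$ and put
$$w=\sum w_j,\qquad Q(z)=\pi\sum w_j|z_j|^2,\qquad \Sigma=\{Q=w\}.$$
The Hamiltonian flow of $Q$ is the circle action $R_\theta z=(e^{2\pi iw_j\theta}z_j)_j$.

**Theorem 3.1.** *Any two $R$-invariant large subsets of $\Sigma$ intersect.*

*Proof.* Suppose that $C_+$ and $C_-$ are disjoint, invariant and large, with a common constant $\kappa$. Put $s=w+1+\kappa+N$. Choose an $R$-invariant homogeneous function $g$ with $g=\mp s$ on $C_\pm$.

For a large integer $d$ let $F_\pm=(d+1)Q\pm g$. Then $F_\pm=(d+1)w-s$ on $C_\pm$. Applying Definition 2.1 with $b=(d+1)w-s+1$ gives, for large $M$,
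$$\operatorname{ind}\{x\in E_M:\Phi_{F_\pm}(x)>0\}\ \ge\ NM-dw+N.\tag{3.1}$$

**Step 1: reduction to a space independent of $d$.** By homogeneity and compactness of the unit sphere, there is a constant $B>0$ such that
$$(Q\pm g)(z+\zeta)\ \ge\ (\tfrac12Q\pm g)(z)-B|\zeta|^2\quad\text{for all }z,\zeta.$$
Fix an integer $m\ge B/\pi$ and set
$$U_\pm=\{y\in S(E_m):\Phi_{Q/2\pm g}(y)>0\}.$$
The torus $T^2$ acts on loops by $((\theta,\varphi)y)(t)=R_\varphi y(t+\theta)$, and it preserves $U_\pm$. Write $\operatorname{ind}_d$ for the index with respect to the circle $G_d=\{(\theta,d\theta)\}$. Its weights on $E_m$ are $l+dw_j$, which are nonzero when $|d|>m$.

Let $d>m$ and $M\ge dw+m$. For $x\in E_M$ put $y(t)=R_{-dt}x(t)$. This substitution turns time translation into the action of $G_d$, and
$$\Phi_{F_\pm}(x)=\Phi_{Q\pm g}(y).$$
Split $y=y^-+y^0+y^+$ into the modes $l<-m$, $|l|\le m$ and $l>m$. The component $y^+$ lies in a representation without zero weights, of complex dimension $NM-dw-Nm$. If $y^+=0$, then
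$$\Phi_{Q\pm g}(y)\le\Phi_{Q/2\pm g}(y^0)+A(y^-)+B\|y^-\|^2\le\Phi_{Q/2\pm g}(y^0).$$
So $\{\Phi_{F_\pm}>0\}$ is covered by the open sets $\{y^+\ne0\}$ and $\{\Phi_{Q/2\pm g}(y^0)>0\}$. By (I1)–(I3) and (3.1),
$$\operatorname{ind}_dU_\pm\ \ge\ Nm+N\quad\text{for all large }d.\tag{3.2}$$

**Step 2: time reversal.** The map $y(t)\mapsto y(-t)$ changes the sign of $A$. It intertwines the actions of $G_d$ and $G_{-d}$, up to inversion of the circle. It carries $U_-$ onto
$$U_-'=\Big\{y\in S(E_m):\Phi_g(y)<-\tfrac12\int Q(y)\Big\}.$$
Thus $\operatorname{ind}_dU_-=\operatorname{ind}_{-d}U_-'$.

On $U_+$ we have $\Phi_g>\frac12\int Q$, so $U_+$ and $U_-'$ have disjoint closures. Separate them by a regular level of a smooth $T^2$-invariant function. This gives disjoint $T^2$-invariant open sets $V_+\supset U_+$ and $V_-\supset U_-'$ that are interiors of compact manifolds with boundary. In particular $H^*_{T^2}(V_-)$ is finite-dimensional in each degree.

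**Step 3: the index is the same for almost all $d$.** Write $H^*(BT^2)=\mathbb Q[u,v]$, with $u,v$ corresponding to $\theta,\varphi$. The Borel construction of $V_-$ for $G_d$ is a circle bundle over the one for $T^2$, with Euler class $\pm(v-du)$. By the Gysin sequence,
$$\operatorname{ind}_dV_-\le k\iff u^k\in(v-du)\,H_{T^2}^{2k-2}(V_-).$$
The right side asserts the solvability of a finite linear system whose coefficients are polynomials in $d$. The ranks of its matrix and of its augmented matrix are constant outside a finite set of $d$.

For $|d|>m$, only the values $k\le N(2m+1)$ matter. Hence $\operatorname{ind}_dV_-$ takes one and the same value for all but finitely many $d\in\mathbb Z$. In particular $\operatorname{ind}_{-d}V_-=\operatorname{ind}_dV_-$ for large $d$. Now (I4) gives
$$\operatorname{ind}_dU_++\operatorname{ind}_dU_-\le\operatorname{ind}_dV_++\operatorname{ind}_dV_-\le 2Nm+N.$$
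This contradicts (3.2). ∎

## 4. Minimax values

Fix a non-integer $\alpha>0$. A continuous function $H\ge0$ is *admissible* if $H-\pi\alpha|z|^2$ is constant outside a compact set. For integers $1\le k<\alpha$ put
$$c_k^M(H)=\sup\big\{c:\operatorname{ind}\{x\in E_M:\Phi_H(x)>c\}>NM-k\big\},\qquad c_k(H)=\liminf_{M\to\infty}c_k^M(H).$$
If $H\ge\pi\alpha|z|^2-C$, every loop with $\Phi_H>C$ has a nonzero mode $l>k$. The set of these loops has index at most $N(M-k)$, so $c_k^M(H)\le C$.

The number $c_k(H)$ is nondecreasing in $k$, nonincreasing in $H$, and 1-Lipschitz in $H$ for the supremum norm.

**Lemma 4.1.** *Let $H_n$ be smooth and admissible, with $\nabla H_n-2\pi\alpha z$ uniformly bounded. Let $x_n\in E_{M_n}$, and suppose that the gradient of $\Phi_{H_n}|_{E_{M_n}}$ at $x_n$ tends to zero. Then a subsequence converges, uniformly and weakly in $W^{1,2}$, to a loop $x$, and $A(x_n)\to A(x)$.*

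*If $M_n\to\infty$, then $i\nabla H_n(x_n)\rightharpoonup\dot x$ weakly in $L^2$. If moreover $H_n=H$, then $x$ is a 1-periodic orbit of $H$.*

*Proof.* The gradient is $-i\dot x_n-\Pi_n\nabla H_n(x_n)$, where $\Pi_n$ is the orthogonal projection onto $E_{M_n}$. So $-i\dot x_n-2\pi\alpha x_n$ is bounded in $L^2$. Since $\alpha\notin\mathbb Z$, the sequence is bounded in $W^{1,2}$. Pass to a weakly convergent subsequence and test against trigonometric polynomials. ∎

We recall the facts about indices that we need. Let $S(t)$ be a loop of real symmetric $2N\times2N$ matrices. The system $\dot\xi=iS\xi$ has a mean index $\Delta(S)$. If it has no nonzero 1-periodic solution, it also has a Conley–Zehnder index $\mathrm{CZ}(S)$. We normalize by $\mathrm{CZ}(\epsilon I)=N$ for small $\epsilon>0$.

The mean index is continuous and $|\mathrm{CZ}-\Delta|\le N$. Multiplying a symplectic path by a loop of degree $j$ adds $2j$ to $\Delta$ [SZ]. Let $n_+^M(S)$ be the positive index of the quadratic form $2A(\xi)-\int\langle S\xi,\xi\rangle$ on $E_M$. In the nondegenerate case, the index theorem ([CZ], in Galerkin form [FQ]) states that
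$$n_+^M(S)=N(2M+1)-\mathrm{CZ}(S)\quad\text{for large }M.\tag{4.1}$$
For a 1-periodic orbit $x$ of $H$, write $\Delta(x)=\Delta(H''(x(\cdot)))$.

**Lemma 4.2.** *Let $H$ be smooth and admissible, and suppose that it vanishes on a nonempty open set. Then $c_k(H)>0$, and there is a 1-periodic orbit $x$ with*
$$\Phi_H(x)=c_k(H),\qquad\Delta(x)\le2k+2N.$$

*Proof.* If $H$ vanishes near $z_0$, then $H(z_0+\zeta)\le C|\zeta|^4$. For loops $\xi$ with only positive modes, the embedding $H^{1/2}\subset L^4$ gives
$$\Phi_H(z_0+\xi)\ge A(\xi)-C'A(\xi)^2.$$
So for a small $\beta>0$ independent of $M$, we have $\Phi_H>\beta/2$ on the sphere of such loops $z_0+\xi\in E_M$ with $A(\xi)=\beta$. This sphere has index $NM$. Hence $c_k^M(H)\ge\beta/2$.

By Lemma 4.1, $\Phi_H|_{E_M}$ satisfies the Palais–Smale condition and has compact critical set. Invariant functions with nondegenerate critical orbits are dense [Wa]. Choose such a function $\Psi$ that is $1/M$-close to $\Phi_H$ in $C^2$ and equals it outside a compact set. Its minimax value $c$, defined as above, is within $1/M$ of $c_k^M(H)$.

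For $\delta>0$, the class $u^{NM-k}$ is nonzero on $\{\Psi>c-\delta\}$ and zero on $\{\Psi>c+\delta\}$. This pair therefore has nonzero equivariant cohomology in degree $2(NM-k)$.

For large $M$ the critical orbits at level $c$ are circles, because $\Psi\le1/M$ on constant loops. By equivariant Morse theory [Wa], such an orbit contributes rational cohomology only in the degree given by the positive index of its Hessian. So $\Psi$ has a critical point $x_M$ at level $c$ with positive index $2(NM-k)$.

Take a subsequence realizing the lower limit that defines $c_k(H)$. By Lemma 4.1 we may assume that $x_M$ converges uniformly to an orbit $x$ of action $c_k(H)$. Put $S=H''(x(\cdot))$. For small $\epsilon>0$ the loop $S-\epsilon I$ is nondegenerate, and for large $M$ its quadratic form dominates the Hessian of $\Psi$ at $x_M$. Thus
$$2(NM-k)\le n_+^M(S-\epsilon I).$$
By (4.1), $\mathrm{CZ}(S-\epsilon I)\le2k+N$, and so $\Delta(S-\epsilon I)\le 2k+2N$. Let $\epsilon\to0$. ∎

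## 5. Integral Lagrangians and their deformations are large

Let $P\subset\mathbb C^N$ be an integral Lagrangian that is diffeomorphic to a principal torus bundle over a torus. Let $a=[\lambda|_P]$ be its area class and $\nu=\mu/2$ half its Maslov class. Both lie in $H^1(P;\mathbb Z)$.

Give $P$ the metric of Lemma 5.2 below. Identify a relatively compact neighbourhood of $P$, called *the chart*, symplectically with $\{|p|<6r\}\subset(T^*P,dp\wedge dq)$.

**Theorem 5.1.** *Let $\eta$ be a closed 1-form representing $a-\nu$, and let $\tau_1\in[0,1]$ satisfy $|\tau_1\eta|\le r$. Then the graph of $\tau_1\eta$ is large, with $\kappa=3N$. In particular, $P$ is large.*

**Lemma 5.2.**

1. *$P$ has a metric for which no nonconstant closed geodesic is contractible and the set $\mathcal L$ of lengths of closed geodesics is closed and discrete.*
2. *For $a'\in H^1(P;\mathbb Z)$ and $c\ne0$, the space of continuous loops $\gamma$ with $a'(\gamma)=c$ has index at most $1$.*
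3. *The space of noncontractible continuous loops has index at most $N$.*

*Proof.* (1) Choose a connection whose curvature has constant coefficients. It defines a metric whose lift to the universal cover is
$$|dx|^2+\sum_i(dy_i+\beta_i)^2,$$
where the $\beta_i$ are 1-forms in the base variables $x$ with linear coefficients.

The dilation $(x,y)\mapsto(sx,s^2y)$ changes the energy of a loop to $s^2E_{\rm hor}+s^4E_{\rm vert}$. For a closed geodesic in the cover, the derivative at $s=1$ vanishes, so the geodesic is constant.

The metric is real analytic. So the energy is analytic on spaces of broken geodesics and has finitely many critical values on compact sets. This gives the claim about $\mathcal L$.

(2) Represent $a'$ by a map $\vartheta:P\to\mathbb R/\mathbb Z$. Send $\gamma$ to $\int_0^1\widetilde{\vartheta\gamma}(t)\,dt\in\mathbb R/\mathbb Z$, where the tilde denotes a lift to $\mathbb R$. Translating time by $\theta$ adds $c\theta$. Apply (I1) and (I3).

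(3) By (I2) it suffices to treat one component. If its loops have noncontractible projection to the base torus, use (2).

Otherwise, lift the projected loop to Euclidean space and contract it linearly to its mean. Parallel transport along this contraction maps the component equivariantly to loops lying in fibres. These have the form $z\cdot\exp\phi(t)$ with $\phi(t+1)=\phi(t)+\xi$, for a fixed lattice vector $\xi\ne0$. Send such a loop to $z\cdot\exp\int_0^1\phi\in P$. This map is equivariant for the fixed-point-free circle action on $P$ generated by $\xi$. Apply (I1) and (I3). ∎

### Proof of Theorem 5.1

Let $F$ be homogeneous and $b>0$, with $F<b$ on the graph of $\tau_1\eta$. Put
$$k=\lfloor b\rfloor+3N+1.$$
Choose a non-integer $\alpha>k$ with $\pi\alpha|z|^2\ge F$. Choose a smooth $G\ge0$ that vanishes on the chart and equals $\pi\alpha|z|^2$ outside a compact set.

Let $h_0$ be smooth on $[0,\infty)$, with $h_0(s)=s$ on $[0,r]$, $h_0''<0$ on $(r,2r)$, and $h_0$ constant on $[2r,\infty)$. For $0<\epsilon<r$ choose a smooth $h_\epsilon$ that vanishes near $0$, is convex on $[0,r]$, and equals $h_0-\epsilon/2$ on $[\epsilon,\infty)$.

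For $K>0$, $0\le\tau\le\tau_1$ and $0\le\epsilon<r$ define
$$H_{K,\tau,\epsilon}=(1+\tau)K\,h_\epsilon\Big(\frac{|p-\tau\eta|}{1+\tau}\Big)+G.$$
The first term is constant for $|p|\ge5r$, and we extend it by that constant. These functions are admissible, and for $\epsilon>0$ they satisfy the hypotheses of Lemma 4.2. For $1\le j\le k$ put $c_j(K,\tau)=c_j(H_{K,\tau,0})$. Then
$$|c_j(K,\tau)-c_j(H_{K,\tau,\epsilon})|\le K\epsilon .$$
In particular $c_j(K,\tau)\ge0$.

The function $F-b-G$ is negative near the graph of $\tau_1\eta$ and outside a compact set. So there is $K_0$ such that
$$H_{K,\tau_1,0}\ge F-b\quad\text{for }K\ge K_0.\tag{5.1}$$
The 1-periodic orbits of $G$ are bounded in $W^{1,2}$, as in Lemma 4.1. Enlarge $K_0$ so that their actions are below $K_0r/2$. From now on $K\ge K_0$.

**Step 1: the possible values.** Put
$$e_\ell(K)=\min_{r\le s\le2r}\big(s\ell-Kh_0(s)\big).$$
We claim that for $K\notin\mathcal L$, and for each $j$ and $\tau$, there is a closed geodesic $\gamma$ of length $\ell\in(0,K)$ such that
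$$c_j(K,\tau)=\nu(\gamma)+(1+\tau)\big(a(\gamma)-\nu(\gamma)+e\big),\qquad e\in\{0,e_\ell(K)\},\qquad \nu(\gamma)\le j+N.\tag{5.2}$$

Let $\epsilon>0$, and let $x$ be a 1-periodic orbit of $H_{K,\tau,\epsilon}$ with positive action. It is nonconstant. It lies in the invariant region where $s=|p-\tau\eta|/(1+\tau)$ is less than $2r$, since orbits outside this region have negative action by the choice of $K_0$.

Translation by $\tau\eta$ is symplectic. So $s$ is constant along $x$, and $x$ projects to a closed geodesic $\gamma$ of length $\ell=Kh_\epsilon'(s)$. Its action is
$$\begin{aligned}\Phi(x)&=a(\gamma)+\tau\int_\gamma\eta+(1+\tau)\big(s\ell-Kh_\epsilon(s)\big)\\&=\nu(\gamma)+(1+\tau)\big(a(\gamma)-\nu(\gamma)+s\ell-Kh_\epsilon(s)\big).\end{aligned}$$
Since $K\notin\mathcal L$, the orbit is of one of two types.

* *Inner:* $s<\epsilon$. Then $|s\ell-Kh_\epsilon(s)|\le K\epsilon$.
* *Outer:* $r<s<2r$. Then $s\ell-Kh_\epsilon(s)=e_\ell(K)+K\epsilon/2$, by concavity of $h_0$.

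In both cases
$$\Delta(x)\ge2\nu(\gamma).\tag{5.3}$$
To see this (compare [Vi]), take a periodic orthonormal frame along $\gamma$ whose first vector is tangent to $\gamma$. It induces a symplectic frame along $x$, which has degree $\nu(\gamma)$ as a loop in $\mathrm{Sp}(2N)$. In this frame the linearized flow is the direct sum of a tangential shear and the normal Jacobi equation.

The shear has mean index zero. The mean index of the normal part is the asymptotic signed number, per period, of crossings of the evolved vertical subspace with the vertical subspace [RS]. These crossings are the conjugate points. They are all positive, because the normal Hamiltonian is positive definite on the vertical subspace. This proves (5.3).

Apply Lemma 4.2 and (5.3), and let $\epsilon\to0$. Only finitely many triples $(\ell,a(\gamma),\nu(\gamma))$ occur with $\ell<K$, so (5.2) follows.

**Step 2: the choice of $K$.** The function $c_j(K,0)$ is nonnegative, nonincreasing and Lipschitz in $K$. By (5.2) and integrality, for $K\notin\mathcal L$ it lies in $\mathbb Z$ or in $\mathbb Z+e_\ell(K)$ for some $\ell\in\mathcal L$.

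Each $e_\ell$ is Lipschitz, with derivative at most $-r$ almost everywhere. Two Lipschitz functions have equal derivatives almost everywhere on the set where they agree. Hence $\partial_Kc_j(K,0)\le-r$ almost everywhere on
$$\{K\ge K_0:c_j(K,0)\notin\mathbb Z\}.$$
This set therefore has measure at most $c_j(K_0,0)/r$. Also, each $e_\ell$ takes integer values at only countably many $K$. So we can fix $K\ge K_0$ with
$$K\notin\mathcal L,\qquad e_\ell(K)\notin\mathbb Z\ \text{ for all }\ell\in\mathcal L,\qquad c_j(K,0)\in\mathbb Z\ \text{ for }1\le j\le k.$$

**Step 3: the values increase.** We show that among $c_1(K,0)\le\dots\le c_k(K,0)$, the value $0$ occurs at most $N$ times and each positive integer at most once. This gives
$$c_k(K,0)\ge k-N.\tag{5.4}$$

Suppose instead that $c_j(K,0)=c_{j+\iota}(K,0)=c$, where $\iota=1$ if $c>0$ and $\iota=N$ if $c=0$. Write $H_\epsilon=H_{K,0,\epsilon}$. Let $\Lambda$ bound $|\nabla H_\epsilon|$ on the chart for all $\epsilon>0$.

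Let $\mathcal K$ be the set of loops in $P$ that are $\Lambda$-Lipschitz as maps to $\mathbb C^N$. It is compact in $C^0$, so its $C^0$ and $L^2$ topologies agree. Let $\mathcal K_c\subset\mathcal K$ be the open and closed subset of noncontractible loops of area $c$. Write $D(x)$ for the $L^2$ distance from $x$ to $\mathcal K_c$. For small $\rho>0$:

* **(a)** The invariant open set $\mathcal N=\{D<2\rho\}\subset L^2$ has index at most $\iota$.
* **(b)** $D>2\rho$ on $\mathcal K\setminus\mathcal K_c$ and on all loops that avoid $\{|p|<r\}$.

Part (b) follows from compactness. For (a), replace $x$ by its average $\bar x(t)=\theta^{-1}\int_t^{t+\theta}x$. If $\|x-y\|<2\rho$ with $y\in\mathcal K_c$, then
$$\|\bar x-y\|_\infty\le2\rho\,\theta^{-1/2}+\Lambda\theta .$$
Choose $\theta$ and then $\rho$ small. Then $\bar x$ lies in the chart, and its projection to $P$ is homotopic to $y$. This construction is continuous and equivariant, so (a) follows from Lemma 5.2(2) and (3).

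*Claim. There is $\sigma>0$ such that, for all small $\epsilon>0$ and all large $M$, the gradient of $\Phi_{H_\epsilon}|_{E_M}$ has norm at least $\sigma$ on $\{\rho\le D\le2\rho\}$.*

Otherwise there are $\epsilon_n\to0$, $M_n\to\infty$ and loops $x_n$ in this shell whose gradients tend to zero. Lemma 4.1 gives a limit $x$ in the shell, with $i\nabla H_{\epsilon_n}(x_n)\rightharpoonup\dot x$.

If $x$ lies in $P$, then $|\dot x|\le\Lambda$ almost everywhere. So $x\in\mathcal K\setminus\mathcal K_c$, contrary to (b).

If not, $x$ solves Hamilton's equation for $H_0$ at all times when it is off $P$. The function $H_0$ is conserved during these times and vanishes exactly on $P$. So $x$ never meets $P$ and is a 1-periodic orbit. Since $K\notin\mathcal L$, it avoids $\{|p|<r\}$, again contrary to (b). This proves the claim.

Choose $0<\delta<1/4$ such that $2\delta<\sigma\rho$, and such that $2\delta<\operatorname{dist}(e_\ell(K),\mathbb Z)$ for the finitely many $\ell\in\mathcal L$ below $K$.

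If $K\epsilon<\delta$, Step 1 shows that every orbit of $H_\epsilon$ with positive action in $[c-\delta,c+\delta]$ is inner, with $a(\gamma)=c$. Such an orbit is $\Lambda$-Lipschitz and lies in $\{|p|<\epsilon\}$. Its projection is noncontractible by Lemma 5.2(1). By Arzelà–Ascoli, all these orbits have $D<\rho$ once $\epsilon$ is small. Fix such an $\epsilon$, small enough for the claim, and write $\Phi=\Phi_{H_\epsilon}$.

Since $c_j(H_\epsilon)>0$, we can choose $c_-$ with
$$\max(0,c-\delta)<c_-<c_j(H_\epsilon)\le c_{j+\iota}(H_\epsilon)<c_+:=c+\delta.$$
There are arbitrarily large $M$ with $c_j^M(H_\epsilon)>c_-$ and $c_{j+\iota}^M(H_\epsilon)<c_+$. Take one so large that the claim holds and all critical points of $\Phi|_{E_M}$ with values in $[c_-,c_+]$ have $D<\rho$. The latter is possible by Lemma 4.1.

The upward gradient flow of $\Phi$ on $E_M$ is complete, because the gradient is globally Lipschitz. Let $Y$ be the open set of points whose trajectories reach $\{\Phi>c_+\}$. It is an increasing union of equivariant copies of $\{\Phi>c_+\}$, so
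$$\operatorname{ind}Y\le NM-j-\iota.$$

Let $\Phi(x)>c_-$ and $x\notin Y$. By the Palais–Smale condition, the trajectory of $x$ accumulates at a critical point with value in $[c_-,c_+]$. So it enters $\{D<\rho\}$. If $x\notin\mathcal N$, it must cross the shell, and $\Phi$ increases by at least $\sigma\rho>c_+-c_-$. This is impossible. Hence $\{\Phi>c_-\}\subset Y\cup\mathcal N$, and
$$NM-j<\operatorname{ind}\{\Phi>c_-\}\le(NM-j-\iota)+\iota .$$
This contradiction proves (5.4).

**Step 4: deformation.** With $K$ fixed, $c_k(K,\tau)$ is continuous in $\tau$. By (5.2) it is a selection from finitely many affine functions, so it is piecewise affine. On each piece,
$$\frac{c_k(K,\tau)-k-N}{1+\tau}=\text{const}+\frac{\nu(\gamma)-k-N}{1+\tau}.$$
This is nondecreasing in $\tau$, because $\nu(\gamma)\le k+N$. At $\tau=0$ it is at least $-2N$, by (5.4). Since $\tau_1\le1$,
$$c_k(K,\tau_1)\ge k-3N>b.$$
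So for all large $M$, the set $\{\Phi_{H_{K,\tau_1,0}}>b\}\subset E_M$ has index at least $NM-k+1\ge NM-b-3N$. By (5.1) it is contained in $\{\Phi_F>0\}$. ∎

## 6. Lifting, and the proof of Theorem 1.1

Let $X=Z/T$ be as in Section 1. Define $Q$, $R$ and $\Sigma$ using the vector $(w_1,\dots,w_N)\in\mathfrak t$.

**Lemma 6.1.** *There is a submanifold $W\subset\Sigma$ and a principal torus bundle $\mathrm{pr}:W\to X$, with $R$-invariant fibres and $\omega|_W=\mathrm{pr}^*\omega_X$. For every Lagrangian $L\subset X$, the Lagrangian $P=\mathrm{pr}^{-1}(L)\subset\mathbb C^N$ has the following properties.*

1. *On loops in a fibre, $a=\nu\in\mathbb Z$.*
2. *Every disk in $(X,L)$ lifts to a disk in $(W,P)$ with the same area and the same Maslov index in $\mathbb C^N$.*

In the toric case $m=0$ one simply has $W=Z$, and the map $\psi$ below is the identity.

*Proof.* Let $T$ act on $\mathbb C^N\times\mathbb C^m$, with weights $\chi_i$ on the new coordinates $y_i$. The moment map is
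$$\hat J(z,y)=J(z)+\pi\sum|y_i|^2\chi_i.$$
It is proper, because the nonconstant polynomials $f_i$ have positive weighted degree $\chi_i(w_1,\dots,w_N)$. Consider the $T$-invariant varieties
$$Y_\theta=\{(z,y):\cos\theta\,f(z)=\sin\theta\,y\},\qquad0\le\theta\le\pi/2.$$
Thus $Y_0=f^{-1}(0)\times\mathbb C^m$ and $Y_{\pi/2}=\mathbb C^N$. Let $\mathbb D\subset\mathbb C$ be the closed disk of area $1$ centred at the origin. The family is smooth for $\theta>0$, and also near the compact set $Z\times\mathbb D^m\subset Y_0$.

Symplectic parallel transport in this family is $T$-equivariant. It preserves $\hat J$, because the horizontal direction is symplectically orthogonal to the fibres, and these contain the $T$-orbits. Near $Z\times\mathbb D^m$ it exists for a short time by compactness, and then up to $\theta=\pi/2$ by properness.

We obtain an equivariant symplectic embedding $\psi$ of a neighbourhood of $Z\times\mathbb D^m$ in $Y_0$ into $\mathbb C^N$, with $J\circ\psi=\hat J$. Put
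$$W=\psi\big(Z\times(\partial\mathbb D)^m\big).$$
This is a principal $T\times(S^1)^m$-bundle over $X$, and $\omega|_W=\mathrm{pr}^*\omega_X$. On $W$ we have $\langle J,\xi\rangle=\sum\xi_j$ for all $\xi\in\mathfrak t$. In particular $W\subset\Sigma$.

For $\xi\in\mathfrak t\cap\mathbb Z^N$, an orbit in $P$ of the corresponding circle has area $\sum\xi_j$. Since $P$ is $T$-invariant, its Maslov index is $2\sum\xi_j$. Each circle $\partial\mathbb D$ bounds a disk of area $1$ and Maslov index $2$. These loops generate the fundamental group of the fibre, which proves (1).

A disk $v$ in $X$ lifts because the bundle is trivial over it, and the lift has the same area. Along the lift, $T\mathbb C^N$ is the symplectic direct sum of $v^*TX$ and the complexified Lie algebra of the structure group. The boundary condition $TP$ is the sum of $TL$ and the real Lie algebra. So the Maslov indices agree, which proves (2). ∎

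*Proof of Theorem 1.1.* Let $L\subset X$ be an integral Lagrangian torus and $P=\mathrm{pr}^{-1}(L)$. Since $X$ is simply connected, $H_1(P;\mathbb Z)$ is generated by fibre loops and boundaries of lifted disks. By Lemma 6.1, $P$ is integral. It is a principal torus bundle over a torus, so it is large by Theorem 5.1. It is also an $R$-invariant subset of $\Sigma$.

By Theorem 3.1, the lifts of any two integral tori intersect. Hence the tori themselves intersect. This proves (2).

For (1), suppose that $L$ is not monotone. By Lemma 6.1, the class $a-\nu\in H^1(P)$ is nonzero and vanishes on fibre loops. So it is the pull-back of a nonzero class on $L$. Since $L$ is a torus, this class is represented by a nowhere vanishing closed 1-form $\eta_0$.

For small $\tau>0$, let $L_\tau$ be the graph of $\tau\eta_0$ in a Weinstein neighbourhood of $L$, and put $P_\tau=\mathrm{pr}^{-1}(L_\tau)$. Then $P_\tau$ is an $R$-invariant subset of $\Sigma$, disjoint from $P$.

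For small $\tau$, the Lagrangian $P_\tau$ is also the graph of a closed 1-form $\beta_\tau$ in the chart of $P$, with $|\beta_\tau|\le r$. A period of $\beta_\tau$ is the symplectic area swept out by a loop during the isotopy from $P$ to $P_\tau$. The swept cylinder lies in $W$, so it has the same area as its projection to $X$. Therefore
$$[\beta_\tau]=\tau\,\mathrm{pr}^*[\eta_0]=\tau(a-\nu).$$
By Theorem 5.1, applied with $\eta=\beta_\tau/\tau$ and $\tau_1=\tau$, the set $P_\tau$ is large. Thus $P$ and $P_\tau$ are disjoint invariant large subsets of $\Sigma$, contradicting Theorem 3.1. ∎

## References

* [BC] P. Biran, K. Cieliebak, *Symplectic topology on subcritical manifolds*, Comment. Math. Helv. 76 (2001).
* [BCSW] K. Blakey, S. Chanda, Y. Sun, C. Woodward, *Augmentation varieties and disk potentials I*, arXiv:2310.17821.
* [Bo] K. Boustany, *Packing integral tori in del Pezzo surfaces*, arXiv:2308.09334.
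* [BSV] M. S. Borman, N. Sheridan, U. Varolgunes, *Quantum cohomology as a deformation of symplectic cohomology*, J. Fixed Point Theory Appl. 24 (2022).
* [CM] K. Cieliebak, K. Mohnke, *Punctured holomorphic curves and Lagrangian embeddings*, Invent. Math. 212 (2018).
* [CZ] C. Conley, E. Zehnder, *Morse-type index theory for flows and periodic solutions for Hamiltonian equations*, Comm. Pure Appl. Math. 37 (1984).
* [EH] I. Ekeland, H. Hofer, *Symplectic topology and Hamiltonian dynamics II*, Math. Z. 203 (1990).
* [Fa] S. Faisal, *Extremal Lagrangian tori in toric domains*, arXiv:2504.13076.
* [FL] S. Faisal, Y. Li, *Lagrangian capacity and chain level string topology*, arXiv:2606.20051.
* [FQ] G. Fei, Q. Qiu, *Periodic solutions of asymptotically linear Hamiltonian systems*, Chinese Ann. Math. Ser. B 18 (1997).
* [FR] E. Fadell, P. Rabinowitz, *Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems*, Invent. Math. 45 (1978).
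* [Gi] A. Givental, *Nonlinear generalization of the Maslov index*, Adv. Soviet Math. 1 (1990).
* [HK] R. Hind, E. Kerman, *Packing Lagrangian tori*, Geom. Topol. 28 (2024); arXiv:2109.01772.
* [Is] S. Ishikawa, *Spectral invariants of distance functions*, J. Topol. Anal. 8 (2016).
* [Pa] *Packing integral Lagrangian tori*, preprint, arXiv:2612.00357.
* [RS] J. Robbin, D. Salamon, *The Maslov index for paths*, Topology 32 (1993).
* [St] M. Struwe, *Existence of periodic solutions of Hamiltonian systems on almost every energy surface*, Bol. Soc. Brasil. Mat. 20 (1990).
* [SZ] D. Salamon, E. Zehnder, *Morse theory for periodic solutions of Hamiltonian systems and the Maslov index*, Comm. Pure Appl. Math. 45 (1992).
* [Vi] C. Viterbo, *A new obstruction to embedding Lagrangian tori*, Invent. Math. 100 (1990).
* [Wa] A. Wasserman, *Equivariant differential topology*, Topology 8 (1969).
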